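\documentclass[11pt, reqno]{amsart}
\usepackage{lmodern}
\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage[all,cmtip]{xy}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thml}{Theorem}
\renewcommand{\thethml}{\Alph{thml}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\BA}{{\mathbb{A}}}
\newcommand{\BC}{{\mathbb{C}}}
\newcommand{\BK}{{\mathbb{K}}}
\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\p}{{\mathbb{P}}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\Mbar}{{\overline M}}
\newcommand{\ev}{{\mathrm{ev}}}
\newcommand{\vir}{{\mathrm{vir}}}
\newcommand{\ch}{{\mathrm{ch}}}
\newcommand{\rc}{{\mathrm{c}}}
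\newcommand{\Aut}{{\mathrm{Aut}}}
\newcommand{\GW}{{\mathsf{GW}}}
\newcommand{\PT}{{\mathsf{PT}}}
\newcommand{\Sym}{{\mathsf{Sym}}}
\newcommand{\Hilb}{{\mathsf{Hilb}}}
\newcommand{\CRC}{{\mathsf{CRC}}}
\newcommand{\sC}{{\mathsf{C}}}
\newcommand{\sI}{{\mathsf{I}}}
\newcommand{\sP}{{\mathsf{P}}}
\newcommand{\sR}{{\mathsf{R}}}
\newcommand{\sS}{{\mathsf{S}}}
\newcommand{\sV}{{\mathsf{V}}}
\newcommand{\bt}{{\mathbf{t}}}

\begin{document}

\title[Wall-crossing for arbitrary surfaces]
{Gromov--Witten/Hurwitz wall-crossing for arbitrary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every smooth projective surface $S$, we determine the change of variables in Nesterov's Gromov--Witten/Hurwitz wall-crossing in terms of stable pairs. After a resummation, it is rational in $e^{iu/2}$ and equal to the change of variables in the quasimap wall-crossing. This was known for del Pezzo surfaces.

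We also prove the relative Pandharipande--Thomas/Gromov--Witten correspondence for $S\times C$, where $C$ is either a fixed curve or the universal curve of genus $0$. No positivity of $S$ is assumed. If $h^1(S)=0$, then in each genus the correspondence for the universal curve is equivalent to the crepant resolution conjecture for $S^{[n]}$. Both hold in all genera if, in addition, $S$ is rational or $K_S$ is ample.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Overview}
Let $S$ be a smooth projective surface, let $n\geq 1$, and let $C_{g,N}\rightarrow \Mbar_{g,N}$ be the universal curve. In \cite{N1,N2}, Nesterov arranged four enumerative theories into the Square,
\[
\xymatrix@C=6em@R=3em{
\Hilb \ar@{-}[r]^{\CRC} \ar@{-}[d]_{\text{quasimap wall-crossing}} & \Sym \ar@{-}[d]^{\mathsf{GW/H}\text{ wall-crossing}}\\
\PT \ar@{-}[r]_{\mathsf{PT/GW}} & \GW }
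\]
The upper row consists of the Gromov--Witten (GW) theories of the Hilbert scheme $S^{[n]}$ and of the orbifold $[S^{(n)}]$. The lower row consists of the Pandharipande--Thomas (PT) and GW theories of $S\times C_{g,N}/\Mbar_{g,N}$, relative to the fibers over the markings. The horizontal sides are the crepant resolution conjecture \cite{BG} and the families version of the correspondence of \cite{MNOP}.

The vertical sides are theorems. Each says that two descendent potentials differ by the substitution
\[\bt(z)\mapsto \bt(z)+I_+(-z),\]
where $I_+$ is a truncated $I$-function. The two $I$-functions are defined by different moduli spaces, one by stable maps and the other by stable pairs. For a del Pezzo surface, the dimension constraint removes almost all of their terms. The remaining ones are compared in \cite{N2}, which gives the equivalence of the horizontal sides. For a general surface, the coefficient of $I_+$ in a curve class $\gamma$ has degree $1-\rc_1(S)\cdot \gamma$. It can therefore involve all twisted sectors and arbitrarily high powers of $z$.

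In this article we compare the two wall-crossings for every surface.

\subsection{Wall-crossing} \label{introwall}
We identify $H^*_{\mathrm{orb}}(S^{(n)})$ with $H^*(S^{[n]})$ as in \cite[Proposition 6.2]{N2}, and denote this space by $\CH$. Let
\[ y=-e^{iu}, \qquad \mathsf s=e^{-iu/2}-e^{iu/2}=(-y)^{-1/2}(1+y).\]
An invariant in a class $\gamma\in H_2(S,\BZ)$ with $c=\rc_1(S)\cdot \gamma$ is counted with the following weight:
\begin{equation}\label{weights}
\begin{aligned}
\Hilb &\colon\ \mathsf s^{c}\,y^{\mathsf k}q^\gamma, &\qquad \Sym &\colon\ \mathsf s^{c}\,u^{\mathsf m}q^\gamma,\\
\PT &\colon\ (-y)^{-c/2}\,y^{\mathsf k}q^\gamma, &\qquad \GW &\colon\ (-iu)^{c}\,u^{\mathsf m}q^\gamma.
\end{aligned}
\end{equation}
Here $\mathsf m$ is the degree of the branching divisor, and $\mathsf k=\chi-n(1-g)$ is the degree of $\det \CO^{[n]}$. Let $\bar\psi_i$ be the pullback of the $\psi$-class from $\Mbar_{g,N}$. For each of the four theories and $\bt\in \CH[z]$, we define
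\[F_g(\bt)=\sum_{2g-2+N>0}\frac{1}{N!}\langle \bt(\bar\psi_1),\dots,\bt(\bar\psi_N)\rangle_{g}.\]
For $\Sym$ and $\Hilb$, we also define $F_g(\bt;\tau)$ by adding $l\geq0$ primary insertions $\tau\in \CH$ with the factor $1/l!$. These markings are forgotten by the map to $\Mbar_{g,N}$. The sign $\equiv$ denotes equality modulo terms of degree at most $2-2g$ in $\bt$.

\begin{thml}\label{A} Let $S$ be any smooth projective surface. There exist series
\[\tau \in \CH[\![q]\!], \qquad T(z)\in z\CH[z][\![q]\!],\]
which vanish at $q=0$ and whose coefficients are rational functions of $(-y)^{1/2}$, such that for all $g\geq0$,
\[F_g^{\GW}(\bt)\equiv F_g^{\Sym}(\bt+T;\tau).\]
If $h^1(S)=0$, the same series satisfy
\[F_g^{\PT}(\bt)\equiv F_g^{\Hilb}(\bt+T;\tau).\]
\end{thml}

The series $\tau$ and $T$ are PT invariants of $S\times \p^1$, given in (\ref{tauT}). If $S$ is del Pezzo, then $T=0$ and $\tau$ is a multiple of the identity class, so we recover \cite[Corollary 5.4]{N2}. We assume $h^1(S)=0$ only because the quasimap wall-crossing is stated under this assumption in \cite{N1}.

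\subsection{Applications}
The comparison of $I$-functions also proves the lower side of the Square in genus $0$.

\begin{thml}\label{B} Let $S$ be any smooth projective surface. For all $N\geq 3$, all curve classes and all relative insertions, the PT class of $S\times C_{0,N}$ in $H^*(\Mbar_{0,N})$ is a rational function, equal to the GW class after $y=-e^{iu}$. The same holds for the invariants of $S\times C$ relative to any set of fibers, where $C$ is a fixed smooth curve of any genus.
\end{thml}

Let $\mathsf{PT/GW}_g$ be the statement $F_g^{\PT}=F_g^{\GW}$, and let $\CRC_g$ be the statement $F_g^{\Hilb}=F_g^{\Sym}$. Both include the rationality of the left-hand side.

\begin{thml}\label{C} Assume $h^1(S)=0$. Then for all $n$:
\begin{itemize}
\item[(i)] $\mathsf{PT/GW}_0$ and $\CRC_0$ hold,
\item[(ii)] $\mathsf{PT/GW}_g \iff \CRC_g$ for every $g$,
\item[(iii)] both hold for every $g$, if $S$ is rational or $K_S$ is ample.
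\end{itemize}
\end{thml}

For the other surfaces with $h^1(S)=0$ and a moving curve of genus $g\geq 1$, we prove only the equivalence (ii), and not the two statements themselves.

Previously, the equivalence was established for del Pezzo surfaces in \cite[Corollary 6.4]{N2}. Combined with \cite{PP2}, it gave the Square for toric del Pezzo surfaces and $(g,N)=(0,3)$. The Square is known in all genera for $S=\BC^2$ by \cite{PT}, and for projective surfaces in the class $\gamma=0$ by \cite{N3}. For K3 and elliptic surfaces, see \cite{Ob,GT,OPi}. Pardon \cite{Pa} proved the correspondence between PT and GW theories for families of semi-Fano threefolds without relative divisors, and Maulik and Ranganathan \cite{MR} proved it for toric pairs. Neither result covers the geometry of Theorem \ref{B}, but we use both.

\subsection{Methods}
The $I$-function is a localised invariant of $S\times \p^1$ relative to a fiber. We allow any ruled threefold $\p(L\oplus \CO)$ over $S$, and proceed in four steps.
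\begin{itemize}
\item We replace the relative conditions by blow-ups of moving points on the divisor at infinity. If $L$ is positive, Pardon's theorem applies to the resulting family.
\item After blowing up the base points of a pencil, twisting $L$ by the pencil gives a linear recurrence. We run it backwards to remove the positivity.
\item We trade descendents for additional relative conditions.
\item We pass from descendents to moving relative fibers by varying Hassett's weights.
\end{itemize}

Several ideas come from earlier work. Oberdieck and Pandharipande \cite{OP} use a localisation vertex to carry information between the two theories for K3 and abelian surfaces, and apply Pardon's theorem to their Hodge integrals. Capping a vertex with rubber is due to \cite{MOOP}. Exchanging tangency conditions for blow-ups goes back to \cite{GPS}, and the operators in our recurrence are analogues of those in \cite{BP}. Section \ref{secFM} is a simple form of the Fulton--MacPherson wall-crossing of \cite{N3}; see also \cite{Vo} for the underlying universality question. The resummation in Theorem \ref{A} follows \cite{CK}, and the treatment of rational surfaces follows \cite{PT}.

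\subsection{Notation and conventions}
We work over $\BC$, and cohomology has complex coefficients. Let $z$ be the equivariant parameter of $\BC^*$. We set $(-y)^{1/2}=e^{iu/2}$ and
\[\BK:=\BC(\!((-y)^{1/2})\!)\otimes_{\BC((-y)^{1/2})}\BC(\!(u)\!).\]
This is a reduced ring. A series in $y$ and a series in $u$ are equal in $\BK$ if and only if they are expansions of the same rational function. We say that an invariant \textit{corresponds} if its PT and GW versions are equal over $\BK$. Sources of stable maps to threefolds may be disconnected, but have no contracted connected components.

\section{Relative invariants}
\subsection{Normalisation}
Let $X$ be a threefold with a smooth divisor $D$. For a curve class $\beta$, let $d_\beta=\rc_1(X)\cdot \beta$ and $n=D\cdot \beta$. We view relative invariants as vectors in
\[\CH_n(D):=\bigoplus_{|\nu|=n}H^*(D^{\ell(\nu)})^{\Aut(\nu)}.\]
In the two theories, the component at a partition $\nu$ is
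\begin{gather*}
\sum_h(-iu)^{d_\beta+\ell(\nu)-n}u^{2h-2}\,\ev_*[\vec M_h(X/D,\beta,\nu)]^{\vir},\\
\sum_\chi(-y)^{-d_\beta/2}y^\chi\, \frac{1}{\prod_i\nu_i}\,\mathsf N_\nu\, \ev_*[P_\chi(X/D,\beta)]^{\vir}.
\end{gather*}
The arrow means that the relative points are ordered, and
\[\mathsf N_\nu\colon H^*(D^{[n]})\rightarrow H^*(D^{\ell(\nu)})\]
is the transpose of the Nakajima correspondence, with the conventions of \cite{MNOP}. If $D$ is disconnected, we take tensor products. With this normalisation, the degeneration formulas of both theories are given by the same pairing,
\begin{equation}\label{pairing}
\langle v,w\rangle=\sum_\nu(-1)^{\ell(\nu)}\frac{\prod_i\nu_i}{|\Aut(\nu)|}\int_{D^{\ell(\nu)}}v_\nu w_\nu.
\end{equation}
For $S\times C$, this normalisation differs from (\ref{weights}) by the sign $(-1)^{n(1-g)}$ on both sides, see \cite[Section 6.3]{N2}.

We need these invariants for families over a smooth quasi-projective base $B$, in which case $D^{\ell(\nu)}$ denotes the fiber power. The fibers may have double loci, disjoint from $D$, near which the family is given by $x_1x_2=b$ for a function $b$ on $B$. We then allow expansions along the double loci \cite{Li,LW,ACFW}. We use three standard properties:
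\begin{itemize}
\item compatibility with base change,
\item the degeneration formula along a double locus present over all of $B$,
\item virtual localisation \cite{GP,GV}.
\end{itemize}
They are identities of cycles on moduli spaces, so they can be restricted to open and closed parts of a torus-fixed locus.

\subsection{Descendents}
Let $\alpha=(\alpha_1,\dots,\alpha_s)$ be positive integers, and let $\sigma_1,\dots,\sigma_s$ be classes on $X$ supported away from $D$ and the double loci. The associated \textit{descendents} are the PT insertion $\prod_j\pi_*(\ch_{\alpha_j+1}(\mathbb F)\sigma_j)$ and the GW insertion
\begin{equation}\label{bar}
\sum_{\Pi}\pm\prod_{J\in \Pi}\ \sum_{|\hat\alpha|\leq|\alpha_J|}\ \prod_a\psi_a^{\hat\alpha_a-1}\cdot \ev^*\Delta_*\Big(\widetilde{\mathsf K}_{\alpha_J,\hat\alpha}\prod_{j\in J}\sigma_j\Big).
\end{equation}
Here $\Pi$ runs through set partitions of $\{1,\dots,s\}$, and $\Delta$ is the small diagonal of $X^{\ell(\hat\alpha)}$. The matrix $\widetilde{\mathsf K}$ is that of Pandharipande and Pixton \cite{PP1}. Its entries are homogeneous polynomials over $\BC(\!(u)\!)$ in the Chern classes of the relative tangent bundle.

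\subsection{Known correspondences}
An effective 1-cycle is \textit{semi-Fano} if each of its components $C$ satisfies $d_{[C]}\geq 0$. Semi-Fano cycles form an open subset $\CZ_{\mathrm{sF}}$ of the relative Chow variety $\CZ$ of a family of threefolds.

\begin{thm}[{\cite[Theorem 1.7]{Pa}}]\label{pardon} For a smooth projective family of threefolds over $B$, the integral of any class in $H_c^*(\CZ_{\mathrm{sF}})$ corresponds. Equivalently, the two virtual classes have the same image in $H_*^{\mathrm{BM}}(\CZ_{\mathrm{sF}})\otimes \BK$.
\end{thm}

\begin{cor}\label{locpardon} Assume $\BC^*$ acts on the fibers. Let $W\subseteq \CZ^{\BC^*}$ be an open and closed subset consisting of semi-Fano cycles. Then the contribution of $W$ to the localisation formula corresponds, as a class in $H_*^{\mathrm{BM}}(W)[z^{\pm}]$.
\end{cor}
\textit{Proof.} Apply Theorem \ref{pardon} to the families over $B\times \p^k$ given by the Borel construction. We obtain an equality in the equivariant Borel--Moore homology of $\CZ_{\mathrm{sF}}$. After inverting $z$, this group is the homology of the fixed locus. By virtual localisation, the component on $W$ is the contribution in question. \qed

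\begin{thm}[\cite{MOOP,PP1,MR}]\label{toric} Let $X$ be a smooth quasi-projective toric threefold, let $D$ be a smooth toric divisor, and let $Z$ be a compact torus-invariant 1-cycle. Consider the equivariant theory of $X/D$ with descendents of fixed points outside $D$. The contribution of the fixed loci whose image cycle in $X$ is $Z$ corresponds.
\end{thm}
\textit{Proof.} If $Z$ has no component in $D$, capped localisation expresses the contribution through capped edges and capped descendent vertices. These correspond by \cite{MOOP,PP1}.

In general, degenerate to the normal cone of $D$. The contribution becomes the pairing of one of the previous kind with the contribution of a single cycle in $\p(N_{D/X}\oplus\CO)$, relative to both sections. After compactifying $D$, this is a projective toric pair. Its equivariant invariants with primary insertions correspond by \cite[Theorem A]{MR}. A primary insertion $\sigma$ acts on the contribution of a cycle $Z'$ by the scalar $\int_{Z'}\sigma$, and the classes of fixed points distinguish invariant cycles. Hence a polynomial in primary insertions isolates each contribution. \qed

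\section{Fulton--MacPherson families}\label{secFM}
\subsection{Rescaling}
Let $\CS\rightarrow B$ be a family of curves or surfaces with sections $p_1,\dots,p_r$ of its smooth locus $\CS^{\mathrm{sm}}$. The sections may meet or coincide. Let $E\subset B$ be a smooth connected divisor. Let $I$ be a set of sections which agree over $E$, and which are disjoint over $E$ from the others. The \textit{rescaling} of $\CS$ at $(E,I)$ is
\[\CS':=\mathrm{Bl}_{p_I(E)}\CS.\]
Over $E$, it acquires a bubble, which is a bundle of projective spaces attached along a hyperplane. All sections lift to the smooth locus.

A \textit{natural class} is a rule which assigns a class $\delta(\CS)\in H^*(B)\otimes\BK$ to each family with sections, compatibly with base change. The families range over a collection closed under base change and rescaling.

Let $s\in H^0(\CO(E))$ be the equation of $E$. Consider the smooth variety
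\[\widetilde B:=\{(s_1,s_2)\in \CO(E)\oplus \CO \mid s_1s_2=s\},\]
on which $\BC^*$ acts with weights $(-1,1)$ and fixed locus $E$. Pull $\CS$ back to $\widetilde B$ and rescale it at $(\{s_2=0\},I)$. The resulting family is
\begin{itemize}
\item $\CS$ over $\{s_2\neq0\}/\BC^*=B$,
\item $\CS'$ over $\{s_1\neq0\}/\BC^*=B$,
\item $\CS_{|E}$ with a bubble over the fixed locus.
\end{itemize}
In the last case all sections in $I$ coincide, because their differences were divisible by $s_1s_2$ and have been divided only by $s_2$. The Borel construction turns this last family into families over $E\times\p^k$, which we call \textit{wall families}.

\begin{lemma}\label{rescale} If a natural class $\delta$ vanishes on the wall families, then
\[\delta(\CS)=0\iff \delta(\CS')=0.\]
\end{lemma}
\textit{Proof.} The Borel construction gives a class $\tilde\delta\in H^*_{\BC^*}(\widetilde B)\otimes \BK$ in each degree. Assume it vanishes on one of the open sets $\{s_i\neq0\}$. Then it is the pushforward of a class $\eta$ from the divisor $\{s_i=0\}$, which is a line bundle over $E$. Restricting to $E$, we obtain
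\[(\pm t+c)\cdot \eta=\tilde\delta_{|E}=0,\]
where $t$ is the equivariant parameter and $c\in H^2(E)$. Hence $\eta=0$ and $\tilde\delta=0$. \qed

\subsection{Linear families}
An \textit{FM family} is a family obtained from a constant family $S\times B$ with sections by base changes and rescalings. It is \textit{linear} if its distinct sections are the origins of distinct bubbles $\p(V_a\oplus\CO)$, each present over all of $B$ and carrying no further bubbles. Here the $V_a$ are vector bundles of rank $2$ on $B$.

\begin{lemma}\label{universal} A natural class on FM families which vanishes on linear families vanishes identically.
\end{lemma}
\textit{Proof.} We may assume $B$ is connected, and use induction on the number of distinct sections. Pullback along a projective birational morphism of smooth varieties is injective on cohomology. We may therefore assume that for $p_i\neq p_j$ the subschemes $B_{ij}=\{p_i=p_j\}$ are divisors, whose union has simple normal crossings. We use a second induction on the sum of all their multiplicities.

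If the sum is zero, distinct sections are disjoint. Pull the family back to $B\times\BA^1$ and rescale it along $B\times 0$ at each of the distinct sections. We get $\CS$ over $B\times 1$ and a linear family over $B\times 0$. Hence $\delta(\CS)=0$.

Otherwise, choose a prime divisor $E$ and a set $I$ of sections, not all equal, which agree over $E$. Choose them so that $|I|$ is maximal. Suppose a section $p_k$ with $k\notin I$ meets $p_I$ over a point of $E$. Then, for a given $i\in I$, some component $E'\neq E$ of $B_{ik}$ meets $E$. For every $j\in I$, the divisor $B_{jk}$ contains $E\cap E'$ but not $E$. By the normal crossings condition it contains $E'$. So the sections in $I\cup\{k\}$ agree over $E'$, contrary to maximality.

We can therefore rescale at $(E,I)$. This subtracts $E$ from $B_{ij}$ for $i,j\in I$, so $\delta(\CS')=0$ by the second induction. The wall families have fewer distinct sections. We conclude by Lemma \ref{rescale}. \qed

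\section{$I$-functions}
\subsection{The vertex}
Let $L$ be a line bundle on $S$, and let $X=\p(L\oplus \CO)$. The scaling action of $\BC^*$ fixes the \textit{source} $S_0$, whose normal bundle is $L$ with weight $z$, and the \textit{sink} $S_\infty$. Let $F$ be the class of a fiber. We view $\gamma\in H_2(S,\BZ)$ as a class in $S_0$.

We will also consider blow-ups of $X$ at points of the sink, and equivariant degenerations of these threefolds. An invariant cycle is \textit{principal} if it has no component in the sink, and all its components outside the source are contracted by the projection to the surface.

\begin{lemma}\label{principal} Being principal is an open and closed condition on invariant cycles.
\end{lemma}
\textit{Proof.} Let $\Sigma$ be the source or the sink, and let $\omega$ be an equivariant divisor class of weight zero on $\Sigma$. If $Z_\Sigma$ is the part of an invariant cycle $Z$ contained in $\Sigma$, then
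\[\int_Z\omega\cdot[\Sigma]=\pm z\,(\omega\cdot Z_\Sigma).\]
Hence $\omega\cdot Z_\Sigma$ is locally constant. For the sink, take $\omega$ ample. For the source, take the pullback of an ample class from the surface, and compare $\omega\cdot Z_\Sigma$ with $\omega\cdot Z$. \qed

\begin{defn} The \textit{vertex}
\[\sV_\gamma\in \CH_n(S)[z^{\pm}]\]
is the contribution of principal cycles to the invariant of $X/S_\infty$ in the class $\gamma+nF$. We set $\sV=\sum_\gamma \sV_\gamma q^\gamma$.
\end{defn}

For $L=\CO$, the vertex is equivalent to the $I$-function. In either theory, define the rubber operator $\sR(z)$ on $\CH$ by
\begin{equation}\label{rubber}
\langle \sR(z)a,b\rangle=\langle a,b\rangle+\Big\langle \frac{a}{z-\psi},b\Big\rangle_{0,2},
\end{equation}
and let $\sR_0$ be its value at $q=0$. The $I$-function is the contribution of the fixed loci with no expansion at $S_\infty$. A principal cycle allows only expansions which carry the class $\gamma=0$. Hence
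\begin{equation}\label{VRI}
\sV(z)=\sR_0(-z)I(z).
\end{equation}

\begin{thm}\label{vertex} The vertex corresponds for all $S$, $L$, $n$ and $\gamma$.
\end{thm}
The proof occupies Sections \ref{seccaps}--\ref{secarb}.

\subsection{Blow-ups at infinity}\label{seccaps}
Let $Y_0=X$ and $\Sigma_0=S_\infty$, viewed as families over a point $B_0$. Inductively, let $B_j=\Sigma_{j-1}$, let $Y_j$ be the blow-up of $Y_{j-1}\times_{B_{j-1}}B_j$ along the diagonal section, and let $\Sigma_j$ be the strict transform of the sink. The family $Y_\ell\rightarrow B_\ell$ is smooth and projective. Its fibers are blow-ups of $X$ at $\ell$ points of the sink, possibly infinitely near. The images of these points define a projective birational morphism
\[(p_1,\dots,p_\ell)\colon B_\ell\rightarrow S^\ell.\]
Let $E_j$ be the total transforms of the exceptional divisors. On a fiber $Y$ with sink $\Sigma$, we have
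\begin{equation}\label{canonical}
\Sigma=S_\infty-\sum_jE_j,\qquad -K_Y=(L-K_S)+2\Sigma.
\end{equation}

For a partition $\mu$ of $n$ of length $\ell$, consider the class
\[\beta=\gamma+\sum_j\mu_j(F-e_j),\]
where $e_j$ is the class of a line in the $j$-th exceptional divisor. Since $\Sigma\cdot\beta=0$, principal cycles of this class are disjoint from the sink. Taking the contribution of principal cycles and pushing it forward along $B_\ell\rightarrow S^\ell$, we define:
\begin{itemize}
\item $Z_{\mu,\gamma}\in H^*(S^{\ell})[z^\pm]$, using the absolute theory of $Y_\ell$,
\item $\sC_\mu=(\sC_{\mu\nu})_\nu\in H^*(S^\ell)\otimes\CH_n(S)[z^\pm]$, using the theory of $Y_\ell$ relative to the source, with $\gamma=0$.
\end{itemize}
Degeneration to the normal cone of the source replaces $Y$ by $X\cup Y$. By Lemma \ref{principal}, it gives
\begin{equation}\label{glue}
Z_{\mu,\gamma}=\langle \sC_\mu,\sV_\gamma\rangle.
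\end{equation}
The part of a cycle counted by $\sC_\mu$ which lies over a given point of $S$ has zero intersection with $\Sigma$. Hence $\sC_{\mu\nu}$ is supported on
\[W_{\mu\nu}=\Big\{(p,w)\in S^{\ell(\mu)}\times S^{\ell(\nu)} \ \Big|\ \sum\mu_jp_j=\sum\nu_iw_i\Big\}.\]

\begin{lemma}\label{capcorr} The classes $\sC_{\mu\nu}$ correspond.
\end{lemma}
\textit{Proof.} The definition of $\sC_{\mu\nu}$ applies to the smooth locus of any FM family, with $L$ pulled back from $S$. Indeed, the relevant fixed loci lie over the points $p_j$, so they are proper over $B_\ell$. Pulling back along sections $(p,w)$, we obtain natural classes. By Lemma \ref{universal}, it is enough to compare them on linear families.

There they are pulled back from the equivariant classes of a disjoint union of planes $\BC^2$. The group $\mathrm{GL}_2\times \BC^*$ acts on each plane and its line bundle. We may restrict to a maximal torus and localise. By induction on $j$, the fixed points of $B_j$ are isolated, and the fibers of $Y_j$ over them are disjoint unions of toric threefolds. The claim follows from Theorem \ref{toric}. \qed

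\begin{lemma}\label{capspan} If $v\in\CH_n(S)[z^\pm]\otimes \BK$ satisfies $\langle \sC_\mu,v\rangle=0$ for all $\mu$, then $v=0$.
\end{lemma}
\textit{Proof.} We use the GW theory. By (\ref{canonical}), $d_\beta=0$. So the coefficient of $z^k$ in $\sC_{\mu\nu}$ is a class on $W_{\mu\nu}$ of dimension
\[2\ell(\mu)+\ell(\nu)-n+k.\]
We have $\dim W_{\mu\nu}\leq 2\ell(\mu)$, with equality only if $\nu$ refines $\mu$. Hence
\[z^{\ell(\nu)-n}\sC_{\mu\nu}=\sC^0_{\mu\nu}+O(1/z),\]
where $\sC^0$ is triangular with respect to refinement. It remains to show that its diagonal entries are invertible.

The top-dimensional components of $W_{\mu\mu}$ are the graphs of the elements of $\Aut(\mu)$. Their multiplicities can be computed where the $p_j$ are distinct, and are all equal to $\prod_jc_{\mu_j}$. Here $c_mz^{m-1}$ is the invariant of $\CO_{\p^1}(-1)^{\oplus2}$ relative to a fiber, with the ramification profile $(m)$. The torus acts trivially on that fiber.

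Consider the genus $0$ term of $c_m$. Suppose the target of a fixed map is expanded. The part of the curve in the rubber is connected, and by stability it is attached to at least two covers of $\p^1$. The obstruction bundle then has a trivial subbundle of weight zero, so the contribution vanishes. The only other fixed map is the totally ramified cover. Its obstruction weights are $\pm kz/m$ for $0<k<m$, so its contribution is nonzero. Hence $c_m\neq0$ in $\BC(\!(u)\!)$. \qed
\\

By (\ref{glue}) and the two lemmas, Theorem \ref{vertex} is equivalent to the correspondence for all $Z_{\mu,\gamma}$.

\subsection{Positive line bundles}
\begin{prop}\label{positive} Assume $(L-K_S)\cdot C\geq0$ for every component $C$ of an effective divisor of class $\gamma$. Then $Z_{\mu,\gamma}$ corresponds.
\end{prop}
\textit{Proof.} A principal cycle is disjoint from $\Sigma$. By (\ref{canonical}), its components outside the source have $d_{[C]}=0$, and its components in the source have $d_{[C]}=(L-K_S)\cdot C$. So it is semi-Fano. We apply Corollary \ref{locpardon} to $Y_\ell\rightarrow B_\ell$, using Lemma \ref{principal}. \qed

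\subsection{Arbitrary line bundles}\label{secarb}
Fix $\mu$ of length $\ell$ and homogeneous classes $\sigma_1,\dots,\sigma_\ell\in H^*(S)$. Let
\[Z(S,L,\gamma):=\int_{S^\ell}Z_{\mu,\gamma}\cdot\sigma_1\otimes\dots\otimes\sigma_\ell.\]
It is a monomial in $z$, so we set $z=1$.

Consider a degeneration of $S$ to $S_1\cup_fS_2$ along a smooth curve $f$, over which $L$ and the $\sigma_j$ extend. Then $S^\ell$ degenerates to the space of $\ell$ points on expansions of $S_1\cup_f S_2$. The components of this space are indexed by the subsets $J$ of points which lie on the side of $S_1$. The points stay in the smooth locus of the universal expanded surface, so the construction of $Y_\ell$ extends over the degeneration. The degeneration formula, applied over each component, gives
\begin{equation}\label{degS}
Z(S,L,\gamma)=\sum_{J}\sum_{\gamma_1,\gamma_2}\big\langle Z_J(S_1/f,\gamma_1),\,Z_{J^c}(S_2/f,\gamma_2)\big\rangle,
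\end{equation}
with the usual signs for odd $\sigma_j$. The vectors on the right lie in $\CH_m(D)$, where $D$ is the total space of $L_{|f}$ and $m=f\cdot \gamma_1$. The pairing (\ref{pairing}) is defined by localisation.

\begin{lemma}\label{recurrence} Let $f\subset S$ be a smooth connected curve with trivial normal bundle, such that $\gamma-[f]$ is neither effective nor zero. If $Z(S,L(kf),\gamma)$ corresponds for all $k\gg0$, then $Z(S,L,\gamma)$ corresponds.
\end{lemma}
\textit{Proof.} Degenerate $S$ to the normal cone of $f$, and then degenerate the new component to a chain of $k+1$ copies of $f\times\p^1$. We extend $L(kf)$ so that it restricts to $L$ on $S$, to $L_{|f}\boxtimes\CO(1)$ on the first $k$ copies, and to $L_{|f}\boxtimes\CO$ on the last one. By the assumption on $\gamma$, each copy carries the class $m[\p^1]$, where $m=f\cdot\gamma$. By (\ref{degS}), in each theory
\[Z(S,L(kf),\gamma)=v\,\mathsf T^kw.\]
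Here $v$ and $w$ are independent of $k$, and $\mathsf T$ is an operator on the finite-dimensional space $\bigoplus_{J}\CH_m(D)$. Its block from $J$ to $J'$ is zero unless $J\subseteq J'$. In that case it is the invariant of one of the first $k$ copies carrying the points $J'\setminus J$.

The diagonal blocks are invertible. Their inverse is the invariant for $L_{|f}\boxtimes\CO(-1)$, because the composition is the invariant of $D\times \p^1$ relative to both ends, which is the identity. So $\mathsf T$ is invertible.

By the Cayley--Hamilton theorem, the difference of the PT and GW sequences satisfies the linear recurrence given by the product of the two characteristic polynomials. The constant term of this product is a unit of $\BK$. Since the difference vanishes for $k\gg0$, it vanishes for all $k\geq0$. \qed
\\

\textit{Proof of Theorem \ref{vertex}.} Let $e$ be the dimension of the space of effective divisors of class $\gamma$, which we may assume is non-empty, and let $M=e+\ell+1$. Choose $M$ general pencils in a sufficiently ample linear system. Their base loci $\Lambda_1,\dots,\Lambda_M$ are reduced and disjoint, and:
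\begin{itemize}
\item[(a)] no member of a pencil contains a component of a divisor of class $\gamma$,
\item[(b)] a divisor of class $\gamma$ meets at most $e$ of the sets $\Lambda_i$.
\end{itemize}
Property (a) holds because these components form a bounded family. For (b), the base locus of a general pencil avoids any given finite set of curves. Hence each successive condition of meeting $\Lambda_i$ lowers the dimension of every irreducible family of divisors obtained so far.

For $I\subseteq\{1,\dots,M\}$, let $S_I$ be the blow-up of $S$ at $\bigcup_{i\in I}\Lambda_i$. We pull back $L$, $\gamma$ and the $\sigma_j$ to $S_I$.
\\

\textit{Step 1.} We show that $Z(S_I,L,\gamma)$ corresponds if $I\neq\emptyset$. Choose $i\in I$, and let $f\subset S_I$ be a general fiber of the $i$-th pencil. Let $C\subset S_I$ be a component of a divisor of class $\gamma$. By (a), either $f\cdot C>0$, or $C$ is an exceptional curve, in which case $(L-K_{S_I})\cdot C=1$. There are finitely many classes of such $C$. So Proposition \ref{positive} applies to $L(kf)$ for $k\gg0$, and we conclude by Lemma \ref{recurrence}.
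\\

\textit{Step 2.} We show that in both theories
\begin{equation}\label{alternating}
\sum_I(-1)^{|I|}Z(S_I,L,\gamma)=0.
\end{equation}
Degenerate $S_I$ to the union of $S_{\{1,\dots,M\}}$ and one surface $Q_x$ for each base point $x$. If $x\in\Lambda_i$ and $i\notin I$, then $Q_x=\p^2$ is attached along a line. If $i\in I$, then $Q_x$ is its blow-up at a point off that line.

A term of (\ref{degS}) is specified by the distribution of the $\ell$ points and by integers $d_x\geq0$. The surface $Q_x$ carries $d_x$ times the class of a line, and the main component carries $\gamma-\sum d_x e_x$, where $e_x$ is the exceptional curve. The factor of the main component does not depend on $I$. If it is nonzero, some divisor of class $\gamma$ on $S$ contains all $x$ with $d_x>0$.

By (b) and the choice of $M$, there is then an index $i$ such that every $x\in\Lambda_i$ has $d_x=0$ and no point lies on $Q_x$. All these $Q_x$ contribute $1$, whether or not $i\in I$. Hence the terms cancel in pairs, which proves (\ref{alternating}).
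\\

By the two steps, $Z(S,L,\gamma)$ corresponds. This finishes the proof. \qed

\subsection{The vertex with descendents}
From now on, $L=\CO$. Let $\sV(\alpha)$ be the vertex with descendents of classes $\sigma_j\otimes[0]$ on $S\times\p^1$, where $\sigma_j\in H^*(S)$. We omit the $\sigma_j$ from the notation.

\begin{thm}\label{descvertex} The vertex $\sV(\alpha)$ corresponds for all descendents.
\end{thm}
\textit{Proof.} Fix $\gamma$, a partition $\nu$ and $\alpha=(\alpha_1,\dots,\alpha_s)$. Let $r=\ell(\nu)+s$. By homogeneity, we may set $z=1$.
\\

\textit{Step 1, natural classes.} Let $\CS$ be an FM family with $r$ sections $w_1,\dots,w_{\ell(\nu)}$, $x_1,\dots,x_s$. Consider
\[(\CS\times\p^1)\setminus(\CS^{\mathrm{sing}}\times\infty)\quad\text{relative to}\quad \CS^{\mathrm{sm}}\times\infty,\]
with descendents of the sections $(x_j,0)$. We sum over the curve classes which project to $\gamma$ on $S$. The principal fixed locus is proper over the evaluation space. Pulling its contribution back along the $w_i$, we get a natural class $\sV_\nu(\alpha)$. The claim is that it corresponds for the constant family over $S^r$.

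Let $\sR_0^{\GW}$ be the rubber operator of the GW theory of $\CS^{\mathrm{sm}}$ at $q=0$. It is a unipotent correspondence supported on pairs of equal 0-cycles, and it commutes with base change. We use this same operator in both theories to define
\[\sI(\alpha):=\sR_0^{\GW}(-z)^{-1}\sV(\alpha).\]
It is enough to show that all $\sI_\nu(\alpha)$ correspond. As in (\ref{VRI}), the GW version of $\sI_\nu(\alpha)$ is the contribution of maps with no expansion at infinity. Such a map consists of a map to $\CS\times 0$ and of totally ramified covers of the lines $w_i\times\p^1$. We call these covers \textit{legs}.

By (\ref{bar}), the GW insertion is a finite sum of terms
\begin{equation}\label{term}
c\cdot\prod_{a=1}^t\psi_a^{k_a}\ev_a^*[(x_{j_a},0)],
\end{equation}
where $c$ is a polynomial over $\BC(\!(u)\!)$ in Chern classes and diagonal classes of $\CS^{\mathrm{sm}}$, pulled back along the sections. Fix one term and positive integers $m=(m_1,\dots,m_t)$. For $A\subseteq\{1,\dots,t\}$, let $\sI_{\nu,m_A}$ be the class without descendents, with additional legs of degree $m_a$ at $x_{j_a}$ for $a\in A$. Let $O_A(m)$ be the GW class with these additional legs only and with $\gamma=0$, so that $O_\emptyset=1$. In both theories, define $J_A(m)$ recursively by
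\[\sI_{\nu,m_A}=\sum_{A'\subseteq A}J_{A'}(m)\,O_{A\setminus A'}(m),\]
and let $J(m)=J_{\{1,\dots,t\}}(m)$. By Theorem \ref{vertex}, $J(m)$ corresponds for constant families.
\\

\textit{Step 2, linear families.} On a linear family, the degeneration formula writes each of the classes $\sI_\nu(\alpha)$ and $cJ(m)$ as a sum of pairings. One factor is the relative invariant of the complement of the bubbles $\p(V_a\oplus\CO)$, and does not depend on the class. The other is the relative invariant of these bubbles, which contain all legs and descendents.

The second factor is pulled back from a $\prod_a\mathrm{GL}_2$-equivariant class. We consider it modulo the ideal of $H^*(\prod_aB\mathrm{GL}_2)$ generated by the classes of real degree greater than $4r$. We collect these factors for all patterns of coinciding sections and all degrees of curves in the bubbles. The degrees are bounded by the degree of $\gamma$ with respect to a very ample class. We thereby obtain vectors
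\[\mathsf b(\sI_\nu(\alpha)),\quad \mathsf b(cJ(m))\]
in one finite-dimensional space, independent of $m$. By Theorem \ref{toric}, they are the same in both theories. In particular, they are defined over $\BC(\!(u)\!)$.
\\

\textit{Step 3, legs span descendents.} We claim that $\mathsf b(\sI_\nu(\alpha))$ lies in the $\BC(\!(u)\!)$-span of the vectors $\mathsf b(cJ(m))$, taken over all terms (\ref{term}) and all $m$.

We compute in the GW theory. The recursion defining $J(m)$ removes the connected components which are contracted over the surface and have only additional legs. In the localisation formula, an additional leg acts as a marking with the insertion
\[\frac{\ev_a^*[(x_{j_a},0)]}{1-m_a\psi_a},\]
multiplied by a nonzero monomial in $u$ which depends only on $m_a$. If it is attached directly to a leg of degree $\nu_i$, then $\psi_a=-1/\nu_i$. This is also the value of the $\psi$-class at a marking placed at the end of that leg. In all other cases, only finitely many powers of $\psi_a$ contribute to $\mathsf b$ in each genus.

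Divide $\mathsf b(cJ(m))$ by the monomials. The result is a Laurent series in $u$, whose order is bounded below uniformly in $m$. Its coefficients are rational functions of $m$ whose denominators are products of the $m_a+\nu_i$. Its Taylor coefficient at $\prod_am_a^{k_a}$ is the contribution of (\ref{term}) to $\mathsf b(\sI_\nu(\alpha))$.

Suppose a $\BC(\!(u)\!)$-linear functional annihilates this series for all positive integers $m_a$. Then it annihilates it identically in $m$, as one sees at each power of $u$. So it annihilates the Taylor coefficients. The claim follows, since the space is finite-dimensional.
\\

\textit{Step 4.} By Step 3, there is a finite combination
\[\delta=\sI_\nu(\alpha)-\sum_ia_i\,c_iJ(m^i),\qquad a_i\in\BC(\!(u)\!),\]
with $\mathsf b(\delta)=0$. In each theory, the part of $\delta$ of real degree at most $4r$ therefore vanishes on linear families. By Lemma \ref{universal}, $\delta$ vanishes for the constant family over $S^r$. Since the classes $J(m^i)$ correspond there, so does $\sI_\nu(\alpha)$. \qed

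\section{Genus $0$}
\subsection{Caps and rubber}
Let
\[\sP(\alpha)\in\CH[z][\![q]\!]\]
be the full equivariant invariant of $S\times\p^1/S_\infty$ with descendents over $0$, and let $\sP$ be the one without insertions. They are polynomial in $z$ because the moduli spaces are proper. Set $\overline{\sR}=\sR\,\sR_0^{-1}$. The localisation formula reads
\begin{equation}\label{birkhoff}
\sP(\alpha)=\overline{\sR}(-z)\sV(\alpha),\qquad \sP(z)=\sR(-z)I(z).
\end{equation}

\begin{prop}\label{caps} The operator $\overline{\sR}$ and all $\sP(\alpha)$ correspond. The vectors $\sP(\alpha)$ generate $(\CH\otimes\BK)[z][\![q]\!]$ as a $\BK[z][\![q]\!]$-module.
\end{prop}
\textit{Proof.} For $\gamma=0$ and the minimal Euler characteristic, the moduli space of stable pairs is $S^{[n]}$. There the descendents are the products of the K\"unneth components of the Chern character of the universal subscheme. These products span $H^*(S^{[n]})$ by \cite{LQW}. So the values of $\sP(\alpha)$ at $q=z=0$ span $\CH$ over Laurent series in $y$. The vectors $\sP(\alpha)_{|q=0}$ are homogeneous, hence they generate $(\CH\otimes\BK)[z]$ by the graded Nakayama lemma. This proves the second claim.

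At $q=0$, we have $\sP(\alpha)=\sV(\alpha)$. Given $v\in\CH$, choose a $\BK[z]$-linear combination of descendents whose vertex at $q=0$ is $v$. Let $\sV'$ and $\sP'$ be its vertex and its full invariant. For $\gamma\neq 0$, (\ref{birkhoff}) gives
\[\sP'_\gamma-\overline{\sR}_\gamma(-z)v=\sum_{\gamma_1+\gamma_2=\gamma,\ \gamma_2\neq0}\overline{\sR}_{\gamma_1}(-z)\sV'_{\gamma_2}.\]
The right-hand side corresponds by Theorem \ref{descvertex} and induction on $\gamma$. On the left, the first term is polynomial in $z$, while the second has only negative powers. Hence $\overline{\sR}_\gamma v$ corresponds. By (\ref{birkhoff}), so do all $\sP(\alpha)$. \qed

\subsection{Moving fibers}
For weights $a\in(0,1]^N$ with $\sum a_i>2$, let $C_a\rightarrow\Mbar_{0,a}$ be the universal curve over Hassett's space \cite{Ha}, with sections $t_1,\dots,t_N$.

\begin{prop}\label{hassett} The absolute invariants of $S\times C_a$ with descendents of classes $\sigma\otimes[t_i]$ correspond, as classes in $H^*(\Mbar_{0,a})$. So do the invariants relative to the fibers over any set of markings of weight $1$, with descendents at the other markings.
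\end{prop}
\textit{Proof.} For a given $a$, the first claim implies the second. Indeed, a marking $t_i$ of weight $1$ is disjoint from the others. Degeneration to its normal cone replaces the descendents at $t_i$ by the relative insertion $\sP(\alpha)_{|z=-\psi_i}$. By Proposition \ref{caps}, these insertions correspond and generate all relative insertions.

We prove the first claim by induction on $N$. Suppose three weights are slightly greater than $2/3$ and the others are very small. Then $\Mbar_{0,a}=(\p^1)^{N-3}$ and the curve is constant. The invariant is the restriction of a $\BC^*$-equivariant class on $(\p^1)^N$, which is determined by its values at the fixed points. By the degeneration formula, each value has the form
\[\langle \sP(\alpha)(z),\sP(\alpha')(-z)\rangle.\]
So the claim holds for these weights. This includes the case $N=3$.

Any two chambers are connected by a path which crosses the walls $\sum_{i\in I}a_i=1$, $|I|\geq2$, one at a time. Let $a_-$ and $a_+$ be weights just below and above such a wall. The reduction morphism $\Mbar_{0,a_+}\rightarrow\Mbar_{0,a_-}$ is birational, so pullback along it is injective. Let $E\subset\Mbar_{0,a_+}$ be the divisor where the markings in $I$ lie on a rational tail. The curve $C_{a_+}$ is the rescaling at $(E,I)$ of the pullback of $C_{a_-}$.

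The difference of the PT and GW invariants is a natural class on families of curves. A wall family is the union of a pullback of $C_{a'}$ and a bubble. Here $a'$ is obtained by replacing $I$ with one marking of weight $1$, and all descendents indexed by $I$ are at the origin of the bubble. Its invariant is therefore the pairing of a relative invariant of $S\times C_{a'}$ with some $\sP(\alpha)$, evaluated at the class of the tangent line at the origin. It corresponds by induction and Proposition \ref{caps}. By Lemma \ref{rescale}, the claim holds for $a_+$ if and only if it holds for $a_-$. \qed
\\

\textit{Proof of Theorem \ref{B}.} The first statement is Proposition \ref{hassett} for $a=(1,\dots,1)$. A fixed marked curve degenerates to a nodal curve whose normalisation consists of rational curves with one or three special points. The second statement then follows from the degeneration formula and the correspondence for $\sP$ and for $N=3$. \qed

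\section{Wall-crossing}
\subsection{Resummation}
Using the PT theory, we define
\begin{equation}\label{tauT}
\tau:=\mathrm{Coeff}_{z^{-1}}\,\overline{\sR}(z)1,\qquad T(z):=z\big(1-\sP(-z)\big).
\end{equation}
Thus $\langle\tau,b\rangle$ is the sum of the rubber invariants $\langle1,b\rangle_{0,2}$ over $\gamma\neq0$. By Proposition \ref{caps}, these series have rational coefficients, and the GW theory gives the same series.
\\

\textit{Proof of Theorem \ref{A}.} We treat the two vertical sides together. Let $\CF'_g$ and $F'_g$ be the descendent and ancestor potentials of $\GW$ or $\PT$. Let $\CF_g$ and $\widehat F_g$ be those of $[S^{(n)}]$ or $S^{[n]}$, where for now $\gamma$ has the same weight as in the threefold theory. For $[S^{(n)}]$ we do not extend the degree. Instead, we keep in $I_+$ the term $u\lambda_{(2)}$ which accounts for the simple ramifications, where $\lambda_{(2)}$ is the class of the partition $(2,1^{n-2})$.

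The wall-crossing formulas of \cite[Corollary 4.4]{N2} and \cite{N1} state that
\begin{equation}\label{wall}
\CF'_g(\bt)=\CF_g(\bt+I_+(-z)),\qquad I_+(z)=[zI(z)-z]_+,
\end{equation}
modulo constant and linear terms if $g=0$.

Let $\sS_{\mathsf x}(z)$ be the operator defined by (\ref{rubber}) for $[S^{(n)}]$ or $S^{[n]}$, with any number of additional insertions $\mathsf x\in\CH[z]$. We use two standard facts \cite{KM,Gi,Ts}. Firstly, $\sS_{\mathsf x}=\sS_{\hat\tau}$, where $\hat\tau\in \CH$ is the coefficient of $z^{-1}$ in $\sS_{\mathsf x}1$. Secondly, for any $\hat\tau\in\CH$,
\begin{equation}\label{KM}
\CF_g(\bt)\equiv \widehat F_g\big([\sS_{\hat\tau}(\bt-z)]_++z;\hat\tau\big).
\end{equation}
In the threefold theory, $\psi_i-\bar\psi_i$ is the divisor where the $i$-th marking lies on a rational bridge. Splitting along it gives, in the same way,
\begin{equation}\label{KM2}
\CF'_g(\bt)\equiv F'_g([\sR\,\bt]_+).
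\end{equation}

The quadratic part of (\ref{wall}) in genus $0$ says that $\sR=\sS_{I_+(-z)}$. Hence $\sR=\sS_{\hat\tau}$, where $\hat\tau$ is the coefficient of $z^{-1}$ in $\sR\,1$. Since $\sR=1+O(1/z)$, (\ref{birkhoff}) gives
\[\big[\sR(z)(I_+(-z)-z)\big]_+=\big[-z\sR(z)I(-z)\big]_+=-z\sP(-z).\]
Substitute this into (\ref{wall}) and (\ref{KM}), and compare with (\ref{KM2}). The map $\bt\mapsto[\sR\,\bt]_+$ is invertible, so
\begin{equation}\label{resummed}
F'_g(\bt)\equiv\widehat F_g(\bt+T;\hat\tau).
\end{equation}

It remains to treat the class $\gamma=0$. By \cite[Section 5]{N2} and \cite[Proposition 8.6]{N1}, whose calculations for $\gamma=0$ apply to all surfaces (see also \cite{N3}), we have $I_{|q=0}=1+\tau_0/z+O(1/z^2)$ with
\[\tau_0^{\GW}=u\lambda_{(2)}+\log\Big(\frac{\sin(u/2)}{u/2}\Big)D_{\rc_1(S)},\qquad \tau_0^{\PT}=\log(1+y)\,D_{\rc_1(S)}.\]
Here $D_A\in\CH$ is the divisor class associated to $A\in H^2(S)$. By (\ref{birkhoff}), it follows that $\sP_{|q=0}=1$ and $\hat\tau=\tau_0+\tau$. The insertions $u\lambda_{(2)}$ restore the extended degree. By the divisor equation, the rest of $\tau_0$ changes the weights of the lower row of (\ref{weights}) into those of the upper row, because
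\[-iu\cdot\frac{\sin(u/2)}{u/2}=\mathsf s=(-y)^{-1/2}(1+y).\]
So (\ref{resummed}) is the claimed formula. \qed

\subsection{The Square}
\textit{Proof of Theorem \ref{C} (i), (ii).} Since $T$ vanishes at $q=0$, the translation by $T$ is invertible. By Theorem \ref{A}, $\mathsf{PT/GW}_g$ is therefore equivalent to
\begin{equation}\label{shifted}
F_g^{\Hilb}(\bt;\tau)=F_g^{\Sym}(\bt;\tau).
\end{equation}
For $g=0$, this holds by Theorem \ref{B}. So the third derivatives of the two primary potentials have the same Taylor expansion at $\tau$. Since $\tau$ vanishes at $q=0$, they have the same expansion at $0$. In genus $0$, primary invariants determine the others, hence $\CRC_0$ holds.

By (\ref{KM}), $F_g(\bt;\tau)$ and $F_g(\bt)$ are related by an invertible change of variables, which is given by $\sS_{\tau_0+\tau}\sS_{\tau_0}^{-1}$. This operator is determined by the quantum differential equation and its value $1$ at $\tau=0$. By $\CRC_0$, it is the same for $\Hilb$ and $\Sym$. Hence (\ref{shifted}) is equivalent to $\CRC_g$. \qed

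\subsection{Higher genus}
\textit{Proof of Theorem \ref{C} (iii).} By (ii), it is enough to prove $\CRC_g$ for $g\geq1$. We may assume $n\geq2$.
\\

\textit{Case 1.} Assume $K_S$ is ample. After forgetting the untwisted markings, the virtual dimension on both sides is at most
\[\rc_1(S)\cdot\gamma+(2n-3)(1-g),\]
since twisted sectors have age at least $1$. So all invariants vanish, unless $g=1$ and $\gamma=0$. In that case the primary invariants agree by \cite[Theorem 3]{N3} and \cite[Section 6.4]{N2}. The $\psi$-classes are removed by the topological recursion relation in genus $1$ and $\CRC_0$.
\\

\textit{Case 2.} Assume $S$ is rational. By deformation invariance, we may assume it is toric. We work equivariantly for its torus, with parameters $t_1,t_2$. Theorem \ref{toric} gives the equivariant version of Theorem \ref{descvertex}. All subsequent arguments, as well as the master space proofs of (\ref{wall}), are equivariant. Hence the equivariant quantum products of $\Hilb$ and $\Sym$ agree.

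The ring $\BK\otimes\BC(t_1,t_2)$ is reduced. So it is enough to compare the two cohomological field theories after any homomorphism from it to an algebraically closed field. At $q=0$, localisation expresses them as direct sums of tensor products of the theories of $\BC^2$. These are semisimple and equal by \cite{PT}. By Teleman's classification \cite{Te}, it remains to compare the $R$-matrices, which agree at $q=0$.

Let $A$ be an equivariant ample class on $S$, and set $\partial q^\gamma=(A\cdot\gamma)q^\gamma$. Write an $R$-matrix as a matrix $\mathsf M(z)$ from the basis of normalised idempotents to a constant basis. As in \cite{PT}, the divisor equation gives
\[z\,\partial\mathsf M=(D_A\ast)\,\mathsf M-\mathsf M\,\mathrm{diag}(a_i),\]
where the $a_i$ are the eigenvalues of $D_A\ast$. This equation is the same for both theories. Let $\mathsf M_\gamma q^\gamma$ be a term of the difference of the two solutions with minimal $A\cdot\gamma>0$. In the idempotent basis at $q=0$, its entries satisfy
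\[\big((A\cdot\gamma)z-a_i(0)+a_j(0)\big)\,(\mathsf M_\gamma)_{ij}=0.\]
They are power series in $z$ over a field, so they vanish. Hence the $R$-matrices agree, and so do the equivariant theories. Setting $t_1=t_2=0$ gives $\CRC_g$. \qed

\end{document}
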